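\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\EG}{\mathbb E^{\mathrm G}}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathscr C}
\newcommand{\cP}{\mathscr P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sech}{\operatorname{sech}}

\title{Exact lower deviations for the short-interval maximum\\ of the Riemann zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

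\begin{document}
\maketitle

\begin{abstract}
We consider the maximum of $\log|\zeta|$ over a random interval of length $2H$ on the critical line, at height $T$. After centering, it is known to be tight. Its random matrix model was recently shown to converge to a sum of two Gumbel variables. We prove that for zeta, the logarithm of the probability of falling $y$ below the centering is asymptotic to $-c_Hy^{\alpha}$, where $\alpha=\pi/(2\arctan e^{-\pi H})$ and $c_H$ is explicit. The same formula holds for large fixed $y$ and for deviations almost as large as $(\log T)^{1/\alpha}$. No unproved hypothesis is used. It follows that the explicit Fyodorov--Hiary--Keating law does not hold for zeta, and that $|\zeta|\le\exp(-(\log T)^{1/\alpha-o(1)})$ throughout some interval of length $2H$. This last exponent is optimal under the Riemann hypothesis and the Farmer--Gonek--Hughes conjecture.
\end{abstract}

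\section{Introduction}

Fix $H>0$ and put $I=[-H,H]$. Let $\tau$ be uniform on $[T,2T]$, with law $\Pr_T$, and set
\[
\zeta_\tau(h)=\zeta(\tfrac12+i\tau+ih),\qquad
M_T=\max_{h\in I}\log|\zeta_\tau(h)|,\qquad
m_T=\log\log T-\tfrac34\log\log\log T .
\]
Fyodorov, Hiary and Keating \cite{FHK,FK} predicted that $M_T-m_T$ has a limit law. For intervals of length $2\pi$ they modelled it on the maximum of the characteristic polynomial of a Haar unitary matrix, for which they predicted the distribution function
\begin{equation}\label{eq:FHK}
x\longmapsto 2e^{-x}K_1(2e^{-x}).
\end{equation}
This is the law of half the sum of two independent Gumbel variables. For matrices the prediction is now a theorem, up to a deterministic shift, by \cite{PZ} and the recent work of Lambert, Najnudel, Paquette and Zeitouni \cite{LNPZ}.

Less is known for zeta. Arguin, Bourgade and Radziwi\l\l\ \cite{ABR1,ABR2} proved that $M_T-m_T$ is tight and that its right tail has order $ye^{-2y}$, in agreement with \eqref{eq:FHK}. For the left tail they obtained a bound that decays like a small power of $y$, whereas the left tail of \eqref{eq:FHK} is doubly exponential.

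We determine the left tail, including the leading constant. Put
\begin{equation}\label{eq:constants}
\phi_0=2\arctan e^{-\pi H},\qquad \alpha=\frac{\pi}{\phi_0},\qquad
c_H=\frac{8}{\pi\alpha\,2^{\alpha}}\exp\Big(\frac1{\phi_0}\int_0^{\phi_0}\log\cot\phi\dif\phi\Big).
\end{equation}

\begin{theorem}\label{thm:main}
Let $H>0$.
\begin{enumerate}
\item[(a)] We have
\[
\lim_{y\to\infty}\liminf_{T\to\infty}\frac{\log\Pr_T(M_T\le m_T-y)}{y^\alpha}
=\lim_{y\to\infty}\limsup_{T\to\infty}\frac{\log\Pr_T(M_T\le m_T-y)}{y^\alpha}=-c_H .
\]
\item[(b)] If $y=y(T)$ satisfies $y/\log\log T\to\infty$ and $y^\alpha\le \log T/(\log\log T)^7$, then
\[
\log\Pr_T(M_T\le m_T-y)\sim-c_H\,y^\alpha .
\]
\end{enumerate}
\end{theorem}

By (a), every subsequential limit of $M_T-m_T$ has the same Weibull-type left tail. This rules out \eqref{eq:FHK}.

\begin{corollary}
For every $H>0$, no subsequential limit law of $M_T-m_T$ is an affine image of \eqref{eq:FHK}.
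\end{corollary}

Part (b) reaches probabilities almost as small as a power of $T$. It therefore bears on the question of how small zeta can be on a whole interval.

\begin{theorem}\label{thm:extreme}
For all large $T$ there is $\tau\in[T,2T]$ such that
\begin{equation}\label{eq:omega}
\max_{|h|\le H}|\zeta(\tfrac12+i\tau+ih)|\le\exp\Big(-\tfrac12\Big(\frac{\log T}{(\log\log T)^7}\Big)^{1/\alpha}\Big).
\end{equation}
Conversely, assume the Riemann hypothesis, and that $\int_u^{u+1}|\log\zeta(\frac12+ix)|\dif x\ll(\log u)^{\kappa}$ for $u\ge2$, with some $\kappa>0$. Then $M_T\ge-C(\log T)^{2\kappa/\alpha}(\log\log T)^2$ for every $\tau\in[T,2T]$.
\end{theorem}

The conjectures of Farmer, Gonek and Hughes \cite{FGH} on the size of $\zeta$ and of its argument allow every $\kappa>1/2$. Together with the Riemann hypothesis, they thus give $\min_\tau M_T=-(\log T)^{1/\alpha+o(1)}$.

We do not prove that $M_T-m_T$ converges in distribution. That part of the conjecture remains open. Nor do we treat general $y\to\infty$ with $y=O(\log\log T)$.

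\subsection{The random Euler product}

Under $\Pr_T$ we write $z_p=p^{-i\tau}$ for each prime $p$. Under $\Pr$, the $z_p$ are independent and uniform on the unit circle. By the Kronecker--Weyl theorem, any finitely many $z_p$ converge in law under $\Pr_T$ to their law under $\Pr$. For a finite set $\cP$ of primes let
\[
\cZ_{\cP}(h)=\prod_{p\in\cP}(1-z_pp^{-1/2-ih})^{-1}.
\]
Put $\ell(u)=\log\E e^{u\Re z_2}$. This function is even and convex, and
\begin{equation}\label{eq:ell}
\ell(u)\le u^2/4,\qquad \ell(u)\asymp\min(|u|,u^2),\qquad|\ell'(u)|\le\min(1,|u|).
\end{equation}
Its Legendre transform $\ell^*$ is finite on $(-1,1)$, and $\ell^*(a)=a^2+O(a^4)$ near $0$.

Call $\mu$ a \emph{test measure} if it is a finite, even, nonnegative measure on $I$. Its Fourier transform and its \emph{cost} are
\[
F(\lambda)=\int\cos(\lambda h)\,\mu(\mathrm dh),\qquad \cC_X(F)=\sum_{p\le X}\ell\Big(\frac{F(\log p)}{\sqrt p}\Big).
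\]

\subsection{Outline of the argument and reduction to three propositions}

If zeta is small on $I$, then its logarithm is very negative when integrated against any test measure. The best Chernoff bound of this kind is found by maximizing $yF(0)-\cC_X(F)$. The heart of the paper is the asymptotic solution of this problem. For large $y$ we write throughout
\[
Y=\alpha c_H\,y^\alpha,\qquad L=\log Y .
\]

\begin{proposition}\label{prop:extremal}
Let $\eps>0$ and let $y$ be large.
\begin{enumerate}
\item[(i)] There is a test measure, with density at most $Y$ and support in $\{|h|\le H-L^{-2}\}$, such that $|yF(0)-Y|\le\eps Y$ and such that $\cC_X(F)\le(1-\frac1\alpha+\eps)Y$ whenever $\log\log X\le Y$.
\item[(ii)] If $\log X\ge(\log y)^3$, then $yF(0)-\cC_X(F)\le(1+\eps)c_Hy^\alpha$ for every test measure.
\end{enumerate}
\end{proposition}

The maximizer gives a change of measure that pushes the Euler product down on all of $I$.

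\begin{corollary}\label{cor:tilt}
Let $\eps>0$, let $y$ be large, and put $X=\exp((\log y)^4)$. There is a test measure with the following properties. Set
\[
B=-\sum_{p\le X}F(\log p)p^{-1/2}z_p,\qquad \cC=\cC_X(F),\qquad \mathrm d\Q=e^{\Re B-\cC}\dif\Pr .
\]
Then $0\le\cC\le yF(0)\le CY$ and $yF(0)-\cC\le(1+\eps)c_Hy^\alpha$. Moreover,
\begin{equation}\label{eq:tilt}
\E_\Q|B-yF(0)|^2=o(Y^2),\qquad \E_\Q|\cZ_\cP(h)|^k\le\exp\Big(-ky+C\sum_{p\in\cP}\frac1p\Big)
\end{equation}
for $h\in I$, $k\in\{2,4\}$, and every finite $\cP$ containing the primes up to $X$.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:extremal}(ii) at $2y$, the functional $yF(0)-\cC_X(F)$ is negative once $yF(0)>CY$. It is weakly continuous, so it has a maximizer. This gives the first assertions.

Put $u_p=F(\log p)/\sqrt p$. Under $\Q$ the $z_p$ are independent with means $-\ell'(u_p)$. Adding a small multiple of $\delta_h+\delta_{-h}$ to the maximizer shows that
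\[
\sum_{p\le X}\ell'(u_p)p^{-1/2}\cos(h\log p)\ge y\qquad(h\in I).
\]
With Hoeffding's lemma this gives the second bound in \eqref{eq:tilt}. Rescaling the maximizer shows that $\E_\Q B=\sum u_p\ell'(u_p)=yF(0)$. Finally, the variance of $B$ is at most $F(0)^2\sum_{p\le X}1/p=o(Y^2)$.
\end{proof}

For Theorem~\ref{thm:main}(b) we may lose powers of $\log T$, and Section~\ref{sec:far} passes from the Euler product to zeta directly. For part (a) we must show that the large primes contribute $m_T$, whatever the small primes do. Given a large integer $K$, we construct in Section~\ref{sec:blocks} a set $\cP_0$ of primes. It contains every $p$ with $\log\log p\le K$, and no $p$ with $\log\log p>K+1$. Put $P_0(h)=\Re\sum_{p\in\cP_0}z_pp^{-1/2-ih}$. In the next two statements, $c$ and $C$ depend only on $H$.

\begin{proposition}\label{prop:U}
Let $g\ge0$ be a continuous function of $(z_p)_{p\in\cP_0}$ with $\E g=1$, and suppose that $\E[g|\cZ_{\cP_0}(h)|^4]\le e^{-4y}$ for all $h\in I$. Then
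\[
\limsup_{T\to\infty}\E_T\big[g\,\one\{M_T>m_T-y+CK\}\big]\le\tfrac14 .
\]
\end{proposition}

\begin{proposition}\label{prop:L}
For every $y\in\R$,
\[
\limsup_{T\to\infty}\Pr_T\big(|\{h\in I:P_0(h)\ge-y\}|\ge e^{-K/9},\ M_T\le m_T-y-CK^2\big)\le\exp(-ce^{K/25}).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Fix $\eps>0$, let $y$ be large, and take $K=\lceil(\log y)^2\rceil$.

For the lower bound use $g=e^{\Re B-\cC}$ from Corollary~\ref{cor:tilt}. By \eqref{eq:tilt}, Chebyshev's inequality and Proposition~\ref{prop:U}, the event
\[
\{M_T\le m_T-(1-\eps)y,\ \Re B<yF(0)+\eps Y\}
\]
has $g\,\Pr_T$-measure at least $1/2$ for large $T$. On this event $g\le\exp((1+\eps)c_Hy^\alpha+\eps Y)$. Its $\Pr_T$-probability is therefore at least $\frac12\exp(-(1+\eps)c_Hy^\alpha-\eps Y)$.

For the upper bound take $\mu$ from Proposition~\ref{prop:extremal}(i). Suppose that $|\{P_0\ge-y\}|<e^{-K/9}$ and $\|P_0\|_{L^2(I)}<Y$. Then
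\[
\int P_0\dif\mu\le-yF(0)+yYe^{-K/9}+Y^2e^{-K/18}\le-yF(0)+1 .
\]
By Chernoff's bound, $\Pr(\int P_0\dif\mu\le -yF(0)+1)\le\exp(1-(1/\alpha-2\eps)Y)$. Since $P_0(h)$ is sub-Gaussian with variance $O(K)$, Jensen's inequality gives $\Pr(\|P_0\|_{L^2(I)}\ge Y)\le Ce^{-cY^2/K}$. Both events are closed and involve finitely many primes, so these bounds also hold for $\limsup_T\Pr_T$. Adding the bound of Proposition~\ref{prop:L}, we find
\[
\limsup_{T\to\infty}\Pr_T\big(M_T\le m_T-(1+\eps)y\big)\le\exp(-c_Hy^\alpha+3\eps Y).
\]
Now let $\eps\to0$.
\end{proof}

\subsection{Discussion and earlier work}

\emph{The exponent.}
The number $2/\alpha$ is a harmonic measure. It is the probability that a Brownian motion started at the midpoint of the interval hits the rest of the critical line before it leaves the critical strip. The exponent is arithmetic in origin. The variables $z_p$ are bounded, so the small primes alone cannot produce a large deviation, and the larger primes oscillate many times across $I$. For $H=\pi$ we have $\alpha\approx30369$. Our result is thus compatible with the numerical agreement reported in \cite{FHK}, where arithmetic corrections were explicitly left aside.

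\emph{The maximum on short intervals.}
Before \cite{ABR1,ABR2}, the leading order of $M_T$ was found in \cite{Naj,ABBRS}, and the second order upper bound in \cite{Har}. Saksman and Webb \cite{SW} showed that the chaos attached to zeta is not exactly Gaussian, so a departure from \eqref{eq:FHK} was to be expected. Off the critical line, see \cite{Oui} for a limit law on growing intervals, and \cite{BFH} for small values at a point and for the minimum.

\emph{Bounds for every interval.}
Balasubramanian and Ramachandra showed that $|\zeta|$ cannot be small throughout an interval of length $C\log\log T$; see \cite{Ram}. Korolev \cite{Kor} treated length $C\log\log\log T$ on the Riemann hypothesis. Karatsuba \cite{Kar} raised the question for shorter intervals.

\emph{Sources of the methods.}
Duality between Dirichlet polynomials with bounded coefficients and functions of exponential type is familiar from the theory of universality; see for example \cite{And}. Section~\ref{sec:extremal} follows the pattern of the Bernstein--Szeg\H{o} extremal problems, with a free endpoint as in weighted potential theory \cite{ST}. The weight in Section~\ref{sec:far} is a resonator in the sense of \cite{Sou}. Sections~\ref{sec:U} and~\ref{sec:L} adapt the barrier method of \cite{ABR1,ABR2}, which in turn draws on branching random walks \cite{Shi} and on the use of the twisted fourth moment in \cite{HRS}. We need versions that are conditional on the small primes and have much smaller error probabilities, so we give full proofs.

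\subsection{Notation}

We write $t=\log\log T$. Constants $c,C>0$ may depend on $H$ and on fixed auxiliary parameters such as $\eps$, but not on $T$, $y$ or $K$. Extend $z_p$ to a completely multiplicative function $z(\cdot)$. A polynomial in the $z_p$ and $\bar z_p$ has \emph{size} at most $N$ if it is a combination of monomials $z(a)\overline{z(b)}$ with $ab\le N$, and the moduli of its coefficients sum to at most $N$.

\section{Preliminaries}

\subsection{Mean values}

\begin{lemma}\label{lem:mean}
There is $\eta>0$ such that the following hold for large $T$ and $|h|\le H+1$.
\begin{enumerate}
\item[(a)] If $W$ has size at most $T^{\eta}$, then $|\E_TW-\E W|\le T^{-1/2}$.
\item[(b)] Let $\cP$ be the set of primes up to $X$. If $R$ is a polynomial in $(z_p)_{p\in\cP}$, without conjugates, of size at most $T^\eta$, then
\[
\E_T|R\,\zeta_\tau(h)|^2\le CX\log T\cdot\E|R\,\cZ_\cP(h)|^2+T^{-1/2}.
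\]
\item[(c)] If $W\ge0$ has size at most $T^\eta$ and involves only primes from $\cP\subset[1,T]$, then
\[
\E_T[W|\zeta_\tau(h)|^4]\le C\exp\Big(4t-4\sum_{p\in\cP}\frac1p\Big)\max_{w\in\C,\ |w|\le81/\log T}\E[W|\cZ_\cP(h+w)|^4]+T^{-\eta}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from $|\E_T(a/b)^{i\tau}|\le Cab/T$ for $a\neq b$. In (b) and (c) we absorb the shift $h$ into the coefficients. We also majorize the range of $\tau$ by a bounded number of smooth dyadic weights $\Phi$.

(b) Write $R=\sum b_kz(k)$. By \cite[Theorem 1]{BCR}, for small $\eta$,
\[
\int|\zeta(\tfrac12+ix)|^2\Big|\sum b_kk^{-ix}\Big|^2\Phi(\tfrac xT)\dif x=\int\Big((\log\tfrac x{2\pi}+2\gamma_0)G(\tfrac12)+G'(\tfrac12)\Big)\Phi(\tfrac xT)\dif x+O(T^{2/5}).
\]
Here $\gamma_0$ is Euler's constant, and
\[
G(\sigma)=\sum_{d,e}b_d\bar b_e\Big(\frac{(d,e)^2}{de}\Big)^\sigma=\E\Big[|R|^2\prod_{p\le X}\frac{1-p^{-2\sigma}}{|1-z_pp^{-\sigma}|^2}\Big].
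\]
The logarithmic derivative of the last product at $\sigma=1/2$ is $O(X)$.

(c) We use the formula of \cite{BBLR}, as stated in \cite[Proposition 4]{HRS}. Let $a,b\le T^\eta$ be composed of primes from $\cP$. After polarization, the formula evaluates $\int|\zeta(\frac12+ix)|^4(a/b)^{-ix}\Phi(x/T)\dif x$ with a power saving. Its main term is the integral of $\E[z(a)\overline{z(b)}\,\Xi_w]/\E\Xi_w$ over the torus $|w_k|=3^k/\log T$, $1\le k\le 4$, where
\[
\Xi_w=\prod_{p\in\cP}\ \prod_{k=1,2}(1-\bar z_pp^{-1/2-w_k})^{-1}\prod_{k=3,4}(1-z_pp^{-1/2-w_k})^{-1}.
\]
Indeed, expanding this ratio prime by prime gives the local factors of \cite{HRS}. The integral is against a complex measure that does not depend on $a,b$ and has total variation $O(T\log^4T)$. We sum over the monomials of $W$. It remains to use $|\E\Xi_w|\asymp\exp(4\sum_{\cP}1/p)$ and the arithmetic--geometric mean inequality for the four factors of $\Xi_w$.
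\end{proof}

\subsection{From sums over primes to integrals}

\begin{lemma}\label{lem:pnt}
Let $F$ come from a test measure with $F(0)\le Y^2$, and let $L/\alpha\le A\le A'-1$. Uniformly as $Y\to\infty$,
\[
\sum_{A<\log p\le A'}\ell\Big(\frac{F(\log p)}{\sqrt p}\Big)=(1+o(1))\int_A^{A'}\ell\big(F(\lambda)e^{-\lambda/2}\big)\frac{e^\lambda\dif\lambda}{\lambda}+O(Y^{-2}\log A').
\]
\end{lemma}

\begin{proof}
Split $[A,A']$ into windows of length between $1$ and $2$, and consider a window at height $\lambda$. If $|F|\le1/Y$ on it, then it contributes $O(Y^{-2}/\lambda)$ to each side.

Otherwise we use $|F^{(k)}|\le H^kY^2$. The Taylor polynomial of degree $\lceil L\rceil$ approximates $F$ on the window to within $Y^{-2}$, and its derivative approximates $F'$ equally well. Put $u=Fe^{-\lambda/2}$, and let $\bar u$ be the maximum of $|u|$ on the window. Markov's polynomial inequality gives $|u'|\le CL^2\bar u$. By \eqref{eq:ell}, the integral over the window is at least $ce^\lambda\lambda^{-1}L^{-2}\ell(\bar u)$, and $|(\ell\circ u)'|\le CL^2\ell(\bar u)$. By the prime number theorem and partial summation, the sum and the integral differ by $O(e^\lambda\lambda^{-10}L^2\ell(\bar u))$. This is a relative error $o(1)$.
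\end{proof}

\section{The extremal problem: the proof of Proposition~\ref{prop:extremal}}\label{sec:extremal}

We measure frequencies on the scale $\lambda=Ls$. The cost will be of $L^1$ type for $s<1$ and of $L^2$ type for $s>1$. The extremal $F$ oscillates for $|s|>s_0$, where
\[
s_0=\sin\phi_0=1/\cosh\pi H\ \ge\ 2/\alpha .
\]

\subsection{Two slit domains}

Let $\Omega=\C\setminus\{s\in\R:|s|\ge s_0\}$. For $s>s_0$ define $\phi\in(0,\pi/2)$ by $s\sin\phi=s_0$, so that $s=1$ corresponds to $\phi_0$. The harmonic measure of $\Omega$ at $0$, pushed forward by $s\mapsto|s|$, is
\[
\mathrm d\varpi=\frac2\pi\dif\phi=\frac2\pi\tan\phi\,\frac{\mathrm ds}s .
\]
Let $k>0$ be bounded on $(s_0,\infty)$, with $\log k\in L^1(\varpi)$. We write $[k]$ for the outer function on $\Omega$ with boundary modulus $k(|s|)$ and with $[k](0)=\exp\int\log k\dif\varpi$. It is bounded and even, and it is positive on both axes within $\Omega$.

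The extremal profile is
\[
k_*(s)=\tfrac12\tan\phi\quad(s_0<s<1),\qquad k_*(s)=\big(\tfrac2\pi\tan\phi\big)^{1/2}\quad(s>1).
\]
Using $\int_0^{\pi/2}\log\tan\phi\dif\phi=0$ and \eqref{eq:constants}, we find
\begin{equation}\label{eq:kstar}
\frac4\pi\int_{s_0}^1k_*\frac{\mathrm ds}s=1-\frac2\alpha,\qquad\frac12\int_1^\infty k_*^2\frac{\mathrm ds}s=\frac1\alpha,\qquad y\exp\int\log k_*\dif\varpi=Y^{1/\alpha}.
\end{equation}

Next let $D=\{|\Im h|<\frac12\}\setminus\{h\in\R:|h|\ge H\}$. In the variable $\frac12+i\tau+ih$, this is the critical strip with the rest of the critical line removed. With principal branches, define on $D$
\[
\mathsf s(h)=\frac{-i\sinh\pi h}{\sqrt{\sinh^2\pi H-\sinh^2\pi h}},\qquad S(h)=\frac1\pi\arccos\frac{\cosh\pi h}{\cosh\pi H}.
\]
The following facts are checked directly.
\begin{itemize}
\item The map $\mathsf s$ is conformal from $D$ onto $\Omega$. It is the composition of $v=\sinh\pi h/\sinh\pi H$ with $-i\tan\arcsin v$. We have $S'=-i\mathsf s$ and $S(0)=\frac12-\frac1\alpha$. On $(-H,H)$ we have $-S''=i\mathsf s'>0$.
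\item On the lines $\Im h=\pm\frac12$ we have $\Re S=\frac12$. The map $\mathsf s$ sends each half of the upper line diffeomorphically onto $(s_0,1)$.
\item On the slits we have $\Re S=0$. The map $\mathsf s$ sends the upper side of each slit diffeomorphically onto $(1,\infty)$.
\end{itemize}

\subsection{Construction of the test measure}

We prove (i). Let $k=\min(k_*,N,N/s^2)$, where $N$ is large and fixed. Put
\begin{equation}\label{eq:g}
A(h)=\sqrt{i\mathsf s'(h)}\ [k](\mathsf s(h)),\qquad \mathfrak g(h)=\sqrt{\frac{LY}{2\pi}}\,A(h)\,e^{LS(h)} .
\end{equation}
Comparison with the outer function $(1+\sqrt{s_0^2-s^2})^{-2}$ gives $|[k](s)|\le C(1+|s|)^{-2}$. Near $\pm H$ we have $|\mathsf s'|\le C|\mathsf s|^3$, and at infinity $|\mathsf s'|\le Ce^{-2\pi|\Re h|}$. Hence $|A(h)|\le Ce^{-\pi|\Re h|}$ on $D$.

The function $\mathfrak g$ is positive and even on $(-H,H)$. Let $\mu$ have density $\mathfrak g$ on $\{|h|\le H-L^{-2}\}$. This density is at most $C\sqrt L\,Y^{1-1/\alpha}\le Y$. Laplace's method gives $F(0)\sim[k](0)Y^{1-1/\alpha}$. By \eqref{eq:kstar}, $|yF(0)-Y|\le\eps Y$ if $N$ is large.

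Cauchy's theorem in the upper half of $D$ gives
\begin{align*}
F(\lambda)&=\int_{\R+i/2}\mathfrak g(h)e^{i\lambda h}\dif h-\int_{|h|>H-L^{-2}}\mathfrak g(h+i0)e^{i\lambda h}\dif h\\
&=:Ye^{-\lambda/2}G_1(\lambda/L)+\sqrt Y\,G_2(\lambda/L).
\end{align*}
Both $G_1$ and $G_2$ are real, because $\mathfrak g(-\bar h)=\overline{\mathfrak g(h)}$. We claim that, in $L^2(\R,\mathrm ds)$,
\begin{equation}\label{eq:stationary}
G_1=2k\cos(L\psi_1+\chi_1)\one_{(s_0,1)}+o(1),\qquad G_2=2k\cos(L\psi_2+\chi_2)\one_{(1,\infty)}+o(1).
\end{equation}
Here the real functions $\psi_j,\chi_j$ do not depend on $L$, and $\psi_j'>0$.

Indeed,
\[
G_1(s)=2\Re\,\sqrt{\frac L{2\pi}}\int_0^\infty A(x+\tfrac i2)\,e^{iL(\Im S(x+i/2)+sx)}\dif x .
\]
The phase has $x$-derivative $s-\mathsf s(x+\frac i2)$. So there is one nondegenerate stationary point $x=\psi_1'(s)>0$ when $s\in(s_0,1)$, and none otherwise. If the amplitude lies in $C_c^\infty(0,\infty)$, the method of stationary phase gives the corresponding statement, with envelope $2|A|/\sqrt{|\mathsf s'|}$. By Plancherel's theorem, both sides are bounded in $L^2$ by a constant times the $L^2$ norm of the amplitude, uniformly in $L$. The statement therefore extends to our $A$, for which $|A|/\sqrt{|\mathsf s'|}=k$.

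The slits are handled in the same way. On the remaining set $H-L^{-2}<|h|<H$ we have $LS=O(1)$, so it contributes $O(1/L)$ to the $L^2$ norm of $G_2$. This proves \eqref{eq:stationary}.

By \eqref{eq:ell}, $\ell(a+b)\le|a|+b^2/4$. Thus $e^\lambda\ell(Fe^{-\lambda/2})\le Y(|G_1|+\frac14G_2^2)$. By \eqref{eq:stationary} and the Riemann--Lebesgue lemma,
\[
\int_{1/\alpha}^\infty\big(|G_1|+\tfrac14G_2^2\big)\frac{\mathrm ds}s\longrightarrow\frac4\pi\int_{s_0}^1k\frac{\mathrm ds}s+\frac12\int_1^\infty k^2\frac{\mathrm ds}s\le1-\frac1\alpha .
\]
With Lemma~\ref{lem:pnt}, this bounds the cost of the primes $p>Y^{1/\alpha}$. The smaller primes cost at most $CF(0)Y^{1/(2\alpha)}=o(Y)$. This proves (i).

\subsection{The matching inequality}

We prove (ii), for small $\eps$. Assume first that $F(0)\le Y^2$ and $\log X\ge L^{5/2}$.

\emph{Step 1. Normalization.}
Let $\mathsf h$ be the inverse of $\mathsf s$. On $\Omega$ put $U(s)=\frac12+S(\mathsf h(s))+is\,\mathsf h(s)$. Then $U'=i\mathsf h$ and $U(0)=1-\frac1\alpha$. The function $U$ is even, and real on $(-s_0,s_0)$. Since $\mathsf h(s)=-H+O(s^{-2})$ at infinity in the upper half-plane, $\Re U=H|\Im s|+O(1)$ on $\Omega$. On the upper side of $(s_0,\infty)$,
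\begin{equation}\label{eq:U}
\Re U(s)=1-\tfrac12\min(s,1),\qquad \Im U'(s)<0\quad(s\ne1).
\end{equation}
For $s>s_0$ write $\tilde F(s)=F(Ls)e^{-L\Re U(s)}$, and let
\[
\cC^*=\frac1Y\int_{s_0}^{L^{3/2}}\ell\big(F(Ls)e^{-Ls/2}\big)e^{Ls}\frac{\mathrm ds}s .
\]
By Lemma~\ref{lem:pnt}, $Y\cC^*\le(1+o(1))\cC_X(F)+1$.

Suppose that $a$ is a real function with $|a|\le1-\eps$ on $(s_0,1+\delta)$ for some fixed $\delta>0$, and with $|a|\le C/s$ everywhere. We use $\ell(u)\ge bu-\ell^*(b)$, with $b=a$ for $s<1$ and $b=ae^{L(1-s)/2}$ for $s>1$. By dominated convergence this gives
\begin{equation}\label{eq:young}
\int_{s_0}^{L^{3/2}}\tilde Fa\,\frac{\mathrm ds}s\le\cC^*+\int_1^\infty a^2\frac{\mathrm ds}s+o(1).
\end{equation}
We shall choose $a$ so that the left side reproduces $F(0)$.

\emph{Step 2. A reproducing formula.}
A Fej\'er mean of $\operatorname{sign}\cos$ provides a trigonometric polynomial
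\[
\Theta(x)=\sum_{j=0}^{r}b_j\cos((2j+1)x),\qquad|\Theta|\le1,
\]
with $b_0\le4/\pi$ as close to $4/\pi$ as we wish. Let $\chi\in C_c^\infty(s_0,1)$ satisfy $0\le\chi\le1$. Define
\[
\rho=\begin{cases}1-\chi+b_0\chi&\text{on }(s_0,1),\\ k_*&\text{on }(1+\frac1N,N),\\ \min(k_*,\frac1{2s})&\text{on the rest of }(1,\infty),\end{cases}
\qquad m=\big[\tfrac\pi2\rho\cot\phi\big].
\]
As $b_0\to4/\pi$, $\chi\to1$ and $N\to\infty$, the function $\frac\pi2\rho\cot\phi$ tends to $1/k_*$. By \eqref{eq:kstar} and dominated convergence, we can fix these parameters so that $m(0)\ge(1-\eps)yY^{-1/\alpha}$.

Let $m_L$ be the product of $m$ and the outer function whose modulus is $1$ for $s\le L^{3/2}$ and $Y^{-3}$ for $s>L^{3/2}$. The logarithm of this second factor is $O(L^{-1/2})$ on bounded sets. The same holds for its derivative near the support of $\chi$.

The function $f(s)=F(Ls)e^{-LU(s)}m_L(s)$ is bounded and analytic on $\Omega$, even, and real on $(-s_0,s_0)$. It satisfies
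\begin{equation}\label{eq:f0}
f(0)\ge(1-2\eps)\,yF(0)/Y .
\end{equation}
On the upper side of the slit, $f=\tilde F|m_L|e^{i\Psi}$ with $\Psi=-L\Im U+\arg m_L$. Since $|\tilde F|\le Y^2$, Poisson's formula gives
\begin{equation}\label{eq:poisson}
f(0)=\int\Re f\dif\varpi=\int_{s_0}^{L^{3/2}}\tilde F\rho\cos\Psi\,\frac{\mathrm ds}s+O(1/Y).
\end{equation}
Also, \eqref{eq:young} with $a=\frac12\rho\operatorname{sign}\tilde F$ shows that $\int|f|\dif\varpi\le2\cC^*+C$.

\emph{Step 3. Higher harmonics are negligible.}
Let $1\le j\le r$ and $\mathcal E(s)=\exp(-L(U(s)-1+s/2))$. By \eqref{eq:U},
\[
\int\tilde F\chi\,e^{i(2j+1)\Psi}\frac{\mathrm ds}s=\int f\,\mathcal E^{2j}\tilde\chi\dif s,\qquad\tilde\chi=\frac{\chi\,e^{2ij\arg m_L}}{s|m_L|}.
\]
The function $\tilde\chi$ is bounded in $C^1$, because $\log|m|$ is smooth on $(s_0,1)$. Again by \eqref{eq:U}, $|\mathcal E(s+i\xi)|\le e^{-cL\xi}$ for $s\in\operatorname{supp}\chi$ and $0\le\xi\le c$. For the same $\xi$, Poisson's formula gives $\int_{\operatorname{supp}\chi}|f(s+i\xi)|\dif s\le C\int|f|\dif\varpi$. By analyticity,
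\[
\frac{\mathrm d}{\mathrm d\xi}\int(f\mathcal E^{2j})(s+i\xi)\tilde\chi(s)\dif s=-i\int(f\mathcal E^{2j})(s+i\xi)\tilde\chi'(s)\dif s .
\]
Integrating over $0\le\xi\le c$, we obtain
\begin{equation}\label{eq:harmonics}
\Big|\int\tilde F\chi\,e^{i(2j+1)\Psi}\frac{\mathrm ds}s\Big|\le\frac CL(\cC^*+1).
\end{equation}

\emph{Step 4. Conclusion.}
Let $a=(1-\chi)\cos\Psi+\chi\,\Theta(\Psi)$ on $(s_0,1)$, and $a=\rho\cos\Psi$ on $(1,\infty)$. Then $|a|\le1$ on $(s_0,1+\frac1N)$. By \eqref{eq:poisson} and \eqref{eq:harmonics},
\[
f(0)=\int_{s_0}^{L^{3/2}}\tilde Fa\,\frac{\mathrm ds}s+o(\cC^*+1).
\]
By the Riemann--Lebesgue lemma and \eqref{eq:kstar}, $\int_1^\infty a^2\,\mathrm ds/s\le\frac1\alpha+o(1)$. We apply \eqref{eq:young} to $(1-\eps)a$ and use \eqref{eq:f0}. This gives
\begin{equation}\label{eq:almost}
(1-4\eps)\,yF(0)\le\cC_X(F)+(1+\eps)Y/\alpha .
\end{equation}

Now let the test measure be arbitrary. The function $\vartheta\mapsto(1-5\eps)y\vartheta F(0)-\cC_X(\vartheta F)$ is concave and vanishes at $0$. By \eqref{eq:almost} it is negative when $\vartheta F(0)=Y^2$, and hence for all larger $\vartheta$. So \eqref{eq:almost} holds for every test measure, with $5\eps$ in place of $4\eps$. Replacing $y$ by $y/(1-5\eps)$ and adjusting $\eps$ proves (ii). \qed

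\section{Deviations up to the extreme scale: Theorems~\ref{thm:main}(b) and~\ref{thm:extreme}}\label{sec:far}

In the first two subsections $y/t\to\infty$ and $Y\le C\log T/t^7$. Thus $L\le t$ and $m_T=o(y)$. It suffices to estimate $\Pr_T(M_T\le-y)$.

\subsection{The upper bound}

Put $\delta=t^{-4}$ and $X=\exp(t^6)$. Selberg's density theorem \cite{Sel} states that $N(\sigma,T)\ll T^{1-(\sigma-1/2)/4}\log T$. So there is an event of probability at least $1-CXT^{-\delta/8}\log T\ge1-e^{-Y}$ on which zeta has no zero with $\Re s>\frac12+\frac\delta2$ and $|\Im s-\tau|\le3X$. We work on this event.

By \cite[Lemma 1]{GS}, such a zero-free rectangle implies that
\begin{equation}\label{eq:GS}
\log\zeta(s)=\sum_{k\le X}\frac{\Lambda(k)}{k^s\log k}+O\big(\log T\,(\log X)^2X^{-\delta/2}\big)
\end{equation}
for $\frac12+\delta\le\Re s\le1$ and $|\Im s-\tau|\le X$. The error is $o(1)$.

Write $u_\sigma(h)=\log|\zeta(\frac12+\sigma+i\tau+ih)|$, and let $\mathsf k(x)=\frac1{2\delta}\sech\frac{\pi x}{2\delta}$. This is a probability density with Fourier transform $\sech(\delta\lambda)$. Subharmonicity in the strip $0\le\sigma\le2\delta$ gives
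\[
\mathsf k*u_0\ \ge\ 2u_\delta-\mathsf k*u_{2\delta}.
\]
We insert \eqref{eq:GS}, and use the identity $2e^{-x}-e^{-2x}\sech x=\sech x$. On the tails of $\mathsf k$ we use the upper bound $u_\sigma(h)\le C\log(T+|h|)$. The prime powers contribute $O(\log t)$. Hence, for $h\in I$,
\[
(\mathsf k*u_0)(h)\ge\Re\sum_{p\le X}\sech(\delta\log p)\,z_pp^{-1/2-ih}-C\log t .
\]

If $M_T\le-y$ and $|h|\le H-L^{-2}$, then the left side is at most $-y+1$. This is because $\mathsf k$ has mass $O(e^{-t^2})$ outside $[-L^{-2},L^{-2}]$. Integrating against the measure of Proposition~\ref{prop:extremal}(i), we get
\[
W:=-\sum_{p\le X}\sech(\delta\log p)F(\log p)p^{-1/2}\Re z_p\ \ge\ (1-2\eps)Y .
\]

Let $Q(w)=\sum_{j\le5Y}w^{2j}/(2j)!$. It is increasing in $|w|$, and $Q(w)\ge e^w/4$ for $0\le w\le Y$. The polynomial $Q(W)$ has size $X^{O(Y)}=T^{o(1)}$. By Lemma~\ref{lem:mean}(a),
\[
\E_TQ(W)\le\E\cosh W+1\le e^{\cC_X(F)}+1 .
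\]
Markov's inequality now gives $\Pr_T(M_T\le-y)\le9\exp(-(1/\alpha-3\eps)Y)$.

\subsection{The lower bound}

Take $X$, $B$ and $\cC$ from Corollary~\ref{cor:tilt}. Then $\log X\le t^4$ and $\log X=o(y)$. With a large constant $A$, define
\[
R=\sum_{j\le AY}\frac{(B/2)^j}{j!}.
\]
This polynomial has size $X^{O(Y)}=T^{o(1)}$, and
\begin{equation}\label{eq:trunc}
\big||R|^2-e^{\Re B}\big|\le2e^{-AY+2|B|}.
\end{equation}
Under $\Pr$, the real and imaginary parts of $B$ have the same symmetric law. So \eqref{eq:ell} and $\cC\le CY$ give $\E e^{8|B|}\le e^{CY}$. If $A$ is large, the right side of \eqref{eq:trunc} therefore has $L^2(\Pr)$ norm at most $e^{-Y}$.

By Lemma~\ref{lem:mean}(a,b), the Cauchy--Schwarz inequality and \eqref{eq:tilt}, we obtain for $h\in I$
\begin{equation}\label{eq:three}
\begin{gathered}
\E_T|R|^2\sim e^{\cC},\qquad\E_T\big[|R|^2|B-yF(0)|^2\big]=o(Y^2)\,e^{\cC},\\
\E_T|R\,\zeta_\tau(h)|^2\le e^{\cC-2y+o(y)}.
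\end{gathered}
\end{equation}

We have $|\zeta_\tau|\le T^2$ within distance $1$ of $I$. So on each subinterval of $I$ of length at most $1/100$, the function $\zeta_\tau$ is within $T^{-2}$ of a polynomial of degree $\lceil\log T\rceil$. Nikolskii's inequality then gives
\[
\max_I|\zeta_\tau|^2\le C(\log T)^2\int_I|\zeta_\tau|^2+T^{-1}.
\]
Together with \eqref{eq:three}, this shows that the event
\[
\{M_T\le-(1-\eps)y,\ |B-yF(0)|\le\eps Y\}
\]
has $|R|^2\,\Pr_T$-measure at least $\frac12e^{\cC}$. On it, $|R|^2\le2e^{yF(0)+\eps Y}$ by \eqref{eq:trunc}. Its probability is therefore at least $\frac14\exp(-(1+\eps)c_Hy^\alpha-\eps Y)$. This completes the proof of Theorem~\ref{thm:main}(b). \qed

\subsection{The smallest maximum}

\begin{proof}[Proof of Theorem~\ref{thm:extreme}]
For \eqref{eq:omega}, take the largest $y$ allowed in Theorem~\ref{thm:main}(b). The event there has positive probability.

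For the converse, take $\mathfrak g$ from \eqref{eq:g} with $Y=(\log T)^{2\kappa}$. On the Riemann hypothesis, $\log\zeta_\tau$ is analytic in the rectangle $-\frac12<\Im h<0$, $|\Re h|<T/2$. Apply Cauchy's theorem to $\mathfrak g\log\zeta_\tau$ there. On the bottom side, $|\mathfrak g|\le C\sqrt L\,Ye^{-\pi|\Re h|}$ and $|\log\zeta_\tau|\le Ct$. On the slits, $|\mathfrak g|\le C\sqrt{LY}e^{-\pi|h|}$, and we use the hypothesis. The vertical sides are negligible. Hence
\[
\Big|\int_I\mathfrak g\log\zeta_\tau\Big|\le Ct\sqrt L\,Y .
\]
Since $\mathfrak g\ge0$ on $I$ and $\int_I\mathfrak g\asymp Y^{1-1/\alpha}$, we conclude that $M_T\ge-Ct\sqrt L\,Y^{1/\alpha}$.
\end{proof}

\section{Blocks of primes and their Gaussian approximation}\label{sec:blocks}

From now on $K$ is large and fixed, and $T\to\infty$. Set
\[
n=\lfloor t\rfloor-2K,\qquad j^*=\min(j,n-j),\qquad a_j=K+j^*,\qquad\theta=1-\frac{3\log n}{4n}.
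\]
Then $n\theta=m_T-2K+O(1)$.

\subsection{The blocks}

We split the primes into disjoint blocks with smooth densities, so that correlations decay very fast in $h$. Let $\varphi\ge0$ be of Gevrey class $2$, supported in $[-1,1]$, with $\sum_{k\in\mathbb Z}\varphi(\cdot-k)=1$. Put the primes with $\log\log p\le K$ in $\cP_0$. For each $j\ge0$, run through the primes with $K+j<\log\log p\le K+j+1$ in increasing order. Put $p$ in $\cP_{j+1}$ when the running sum of $\varphi(\log\log p-K-j-1)$ passes an integer, and in $\cP_j$ otherwise.

For $j\ge1$, the counting function of $\cP_j$ is within $2$ of $\sum_{p\le x}\varphi(\log\log p-K-j)$. By the prime number theorem, for $|u|\le2H+4$ and $k\in\{0,1,2\}$,
\begin{equation}\label{eq:cov}
\sum_{p\in\cP_j}\frac{(e^{-K-j}\log p)^k}{p^{1+iu}}=\int\varphi(v)e^{kv}\exp(-iue^{K+j+v})\dif v+O\big(\exp(-e^{(K+j)/3})\big).
\end{equation}
The integral is $O(\exp(-c|ue^{K+j}|^{1/2}))$. It equals $1$ when $k=u=0$. Define
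\[
P_j(h)=\Re\sum_{p\in\cP_j}z_pp^{-1/2-ih},\qquad\dot P_j=e^{-K-j}P_j' .
\]
Let $\EG$ denote expectation when the $z_p$ are replaced by independent standard complex Gaussians. Under both $\E$ and $\EG$, and for $j\ge1$, the variables $P_j(h)$ and $\dot P_j(h)$ are uniformly sub-Gaussian.

Consider a polynomial in values of $P_j$ and $\dot P_j$ at points of $[-H-2,H+2]$. We call it \emph{$j$-admissible} if its degree, and the logarithm of the sum of the moduli of its coefficients, are at most $e^{a_j/5}$. Averages of such polynomials are also called $j$-admissible.

\begin{lemma}\label{lem:gauss}
Let $Q_j$ be $j$-admissible for $1\le j\le n$.
\begin{enumerate}
\item[(a)] If $g$ is a fixed polynomial in the variables of $\cP_0$, then $g\prod_jQ_j$ has size at most $T^{\eta/2}$.
\item[(b)] We have $|\E Q_j-\EG Q_j|\le\exp(-e^{a_j/4})$. If $Q_j=\prod_iQ_{j,i}$, and the points in different factors are at distance at least $e^{-K/4}$, then also $|\E Q_j-\prod_i\EG Q_{j,i}|\le\exp(-e^{a_j/4})$.
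\end{enumerate}
\end{lemma}

\begin{proof}
The logarithm of the size is at most $C\sum_je^{a_j/5}e^{K+j+1}\le Ce^{-4K/5}\log T$. This gives (a).

For (b), expand each joint moment of degree $d\le e^{a_j/5}$ in cumulants. There are at most $d^d$ terms. A cumulant of order $k\ge3$ is at most $(Ck)^k\sum_{\cP_j}p^{-3/2}$. By \eqref{eq:cov}, covariances at distance at least $e^{-K/4}$ are $O(\exp(-e^{a_j/3}))$. Discarding both kinds of term changes the moment by at most $(Cd)^{2d}\exp(-e^{a_j/3})$.
\end{proof}

\subsection{Polynomial approximations of point masses}

Fix an even probability density $\psi$ whose Fourier transform is of Gevrey class $2$ and supported in $[-1,1]$. All derivatives of $\psi$ are bounded by $1$ on $\R$, and $|\psi(x+i\xi)|\le Ce^{|\xi|-c|x|^{1/2}}$.

For given $j$, put $\epsilon_j=e^{-a_j/100}$, $\sigma=\epsilon_j^2$, $d=\lceil e^{a_j/10}\rceil$ and $\psi_j=\sigma^{-1}\psi(\cdot/\sigma)$. Let $q_j(x)$ be the Taylor polynomial of $\psi_j$ of degree $2d-1$, plus
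\[
\frac{(x/\sigma)^{2d}}{\sigma\,(2d)!}+e^{-d}.
\]
Then $q_j\ge\psi_j+e^{-d}$ on $\R$.

Let $|v|\le2a_j$ and write $q=q_j(P_j(h)-v)$. This polynomial has degree $2d$ and coefficient sum at most $e^d$. Since $\sigma\sqrt d$ is large, Taylor's theorem and the decay of $\psi$ give, under both $\E$ and $\EG$,
\begin{equation}\label{eq:q1}
\begin{gathered}
\|q-\psi_j(P_j(h)-v)\|_4\le2e^{-d},\qquad\|q\|_4\le C/\sigma,\\
\big\|q\,\one\{|P_j(h)-v|>\epsilon_j\}\big\|_4\le\exp(-e^{a_j/300}).
\end{gathered}
\end{equation}
Let $\gamma(v)=\pi^{-1/2}e^{-v^2}$. The small terms in \eqref{eq:q1} are negligible compared with $\gamma(v)\ge ce^{-4a_j^2}$. By \eqref{eq:cov} and Lemma~\ref{lem:gauss}(b),
\begin{equation}\label{eq:q2}
\E q=(1+O(a_j\epsilon_j))\gamma(v),\qquad\EG q=(1+O(a_j\epsilon_j))\gamma(v).
\end{equation}
The sum $\sum_ja_j\epsilon_j$ is small when $K$ is large.

For a vector $v$ we write $w_j(v)=\sum_{i\le j}(v_i-\theta)$. We also put $\beta_j=10\log(1+j^*)$.

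\section{The large primes do not add more: the proof of Proposition~\ref{prop:U}}\label{sec:U}

By uniform approximation from above, we may take $g$ to be a polynomial. The hypotheses then hold up to a factor $2$. Let $I'=[-H-1/t,H+1/t]$ and $b_j=K+\beta_j$. Put
\[
w_j(h)=\sum_{i=1}^j(P_i(h)-\theta),\qquad N_j(h)^2=P_j(h)^2+\int_{-1}^1\dot P_j(h+e^{-K-j}x)^2\dif x .
\]
Let $\nu(h)$ be the largest $j\le n$ such that $N_i(h)\le a_i$ for all $1\le i\le j$. Define the event
\[
\mathscr G=\{\text{for all }h\in I':\ \nu(h)\ge n/2,\text{ and }w_j(h)\le b_j\text{ for all }j\le\nu(h)\}.
\]

\emph{Step 1. A majorant.}
For an interval $J$, let $\mathscr A_j(J)$ be the set of $v\in\prod_{i\le j}[-2a_i,2a_i]$ with $w_i(v)\le b_i+2$ for $i<j$ and $\operatorname{dist}(w_j(v),J)\le1$. Put
\[
W_j(h;J)=2\int_{\mathscr A_j(J)}\prod_{i\le j}q_i(P_i(h)-v_i)\dif v\ \ge0 .
\]
Then $W_j(h;J)\ge1$ whenever
\begin{equation}\label{eq:major}
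|P_i(h)|\le a_i+1\ \ (i\le j),\qquad w_i(h)\le b_i+1\ \ (i<j),\qquad w_j(h)\in J .
\end{equation}
To see this, use $q_i\ge\psi_i$ and integrate over the box $|v_i-P_i(h)|\le\epsilon_i$. The set $\mathscr A_j(J)$ has volume $T^{o(1)}$, so Lemmas~\ref{lem:mean} and~\ref{lem:gauss}(a) apply to $gW_j$.

\emph{Step 2. The event $\mathscr G$ is likely.}
Let $j\le n/2+1$, and take a grid of mesh $e^{-K-j}$. If $h_0$ is the grid point nearest to $h$, then by Sobolev's inequality
\[
N_j(h)^2\le C\int_{-2}^2(P_j^2+\dot P_j^2)(h_0+e^{-K-j}x)\dif x .
\]
The $k$th moment of the right side is at most $(Ck)^k$. Taking $k=10a_j$, we find that $\{\max_{I'}N_j>a_j\}$ has $g\,\Pr_T$-measure at most $Ce^{K+j}e^{-100a_j}$. The sum over these $j$ is small.

Next suppose that $w_j(h)>b_j$ for some $h\in I'$ and a minimal $j\le\nu(h)$. For $i\le j$ and $|h'-h|\le e^{-K-j}$,
\[
|P_i(h')-P_i(h)|\le a_i\,(e^{K+i}|h'-h|)^{1/2}.
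\]
So every $h'$ with $|h'-h|\le ce^{-K-j}a_j^{-2}$ satisfies \eqref{eq:major} with $J=[b_j-1,\infty)$. We apply Markov's inequality to $\int W_j(h';J)\dif h'$. By \eqref{eq:q2} and Lemma~\ref{lem:ballot}(a), this happens with $g\,\Pr_T$-measure at most
\[
C\sum_{j\le n}e^{K+j}a_j^2\cdot e^{-j}b_j^4e^{-2\theta b_j}+o(1)\le Ce^{-K/2}.
\]
Hence $\E_T[g\one_{\mathscr G^c}]\le1/8$.

\emph{Step 3. The fourth moment on $\mathscr G$.}
For $n/2\le j\le n$ let
\[
V_j(h)=W_j(h;(-\infty,b_j])\,\big(N_{j+1}(h)/a_{j+1}\big)^{20a_{j+1}},
\]
with the last factor omitted when $j=n$. On $\mathscr G$ we have $\sum_jV_j(h)\ge V_{\nu(h)}(h)\ge1$ for all $h\in I'$.

We apply Lemma~\ref{lem:mean}(c) to $gV_j(h)$, taking for $\cP$ the union of the blocks that occur. The prefactor there is at most $e^{CK+4(n-j)}$. For fixed $v$, the expectation factors over the blocks. The block $\cP_0$ contributes at most $Ce^{-4y}$, by the hypothesis and continuity. The block $\cP_{j+1}$ contributes at most $e^{-100a_{j+1}}$, by the Cauchy--Schwarz inequality.

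For $1\le i\le j$, write $|\cZ_{\cP_i}(h+w)|^4=e^{4P_i(h)+\Delta_i}$. We have $|w|\log p\le Ce^{-a_i}$ on $\cP_i$. So $\Delta_i$ is centered and sub-Gaussian, with variance $O(e^{-2a_i})$. Split according to whether $|\Delta_i|\le\epsilon_i$ and $|P_i(h)-v_i|\le\epsilon_i$. By H\"older's inequality, \eqref{eq:q1} and \eqref{eq:q2},
\[
\E\big[q_i(P_i(h)-v_i)|\cZ_{\cP_i}(h+w)|^4\big]\le(1+Ca_i\epsilon_i)\,e^{4v_i}\gamma(v_i).
\]
We integrate over $v$ with Lemma~\ref{lem:ballot}(a). The result is
\begin{align*}
\E_T\big[g\one_{\mathscr G}|\zeta_\tau(h)|^4\big]&\le e^{CK-4y}\sum_{n/2\le j\le n}e^{4(n-j)}\,e^{-100(n-j)}\,e^{4j\theta-j}\,b_j^4e^{3b_j}\\
&\le e^{CK-4y+4m_T}/\log T .
\end{align*}

\emph{Step 4. From the integral to the maximum.}
For $|h|\le H+1$ we have $\zeta_\tau(h)=\mathcal D(h)+O(T^{-1/2})$, where $\mathcal D(h)=\sum_{k\le T}k^{-1/2-i\tau-ih}$. The function $\mathcal D$ is reproduced by convolution with a fixed Schwartz kernel, rescaled to width $1/\log T$. Since $\E_T|\mathcal D(h)|^2\le C\log T$ for all real $h$, the part of this convolution at distance greater than $1/t$ tends to $0$ in probability, uniformly on $I$. By H\"older's inequality, with probability tending to $1$,
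\[
\max_I|\zeta_\tau|^4\le C\log T\int_{I'}|\zeta_\tau|^4+1 .
\]
Steps 2 and 3 and Markov's inequality complete the proof. \qed

\section{The large primes do not add less: the proof of Proposition~\ref{prop:L}}\label{sec:L}

We run a second moment argument in many separated sets at once. First we show that a regular high point of the Euler product forces a high point of zeta.

\subsection{From the Euler product to zeta}

Put $r=e^{-K-n}$, and measure the oscillation near $h$ by
\[
\mathscr O(h)=\sum_{j=1}^n(1+j^*)^{14}\int_{|x|\le1/(tr)}\Big[\big(P_j(h+rx)-P_j(h)\big)^8+\big(rP_j'(h+rx)\big)^8\Big]\frac{\mathrm dx}{1+x^2}.
\]

\begin{lemma}\label{lem:link}
There is an event $\mathscr N$ with $\limsup_T\Pr_T(\mathscr N)\le\exp(-e^K/2)$, outside which
\[
M_T\ge\sum_{j=0}^nP_j(h)-CK-C\mathscr O(h)^{1/4}\qquad\text{for all }|h|\le H-1/t .
\]
\end{lemma}

\begin{proof}
Let $\cZ$ be the Euler product over $\cP_0\cup\dots\cup\cP_n$. This set contains all primes up to $e^{1/r}$. So the Dirichlet series of $\zeta_\tau/\cZ$ has no terms with $1<k\le e^{1/r}$. Shifting the contour into the region of absolute convergence gives
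\begin{equation}\label{eq:link}
\int_\R\frac{\zeta_\tau(h+rx)}{\cZ(h+rx)}\,\psi(x)\dif x=1+o(1),
\end{equation}
where the error comes from the pole.

Let $P=\sum_{j=1}^nP_j$. By Sobolev's inequality and Lemma~\ref{lem:mean}(a), $\E_T\max_{[u,u+1]}P^6\le Ct^3\log T$ for every $u\in\R$. For zeta we use the second moments of $\zeta$ and $\zeta'$ when $|u|\le\log^3T$, and the bound $|\zeta_\tau(u)|\le C(T+|u|)$ otherwise. We find that, with probability tending to $1$,
\[
|\zeta_\tau(u)/\cZ(u)|\le\exp\big(((1+|u|)\log T)^{1/3}\big)\qquad\text{for all }u\in\R .
\]
Then the range $|x|>1/(tr)$ contributes $o(1)$ to \eqref{eq:link}.

Next consider the prime powers in $\log|\cZ|$. Those from $\cP_0$ contribute $O(K)$. The others contribute $O(1)$ uniformly on $I$, except with probability
\[
C\sum_{\log p>e^K}\frac{\log^2p}{p^2}+o(1),
\]
by Sobolev's inequality and the second moment. Also $P_0(h+rx)=P_0(h)+o(1)$ for $|x|\le1/(tr)$. In the same range, Sobolev's inequality gives $|P(h+rx)-P(h)|\le C\mathscr O(h)^{1/8}(1+|x|)^{1/4}$. So \eqref{eq:link} implies
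\[
\frac12\le\exp\Big(M_T-\sum_{j=0}^nP_j(h)+CK\Big)\int\exp\big(C\mathscr O(h)^{1/8}(1+|x|)^{1/4}-c|x|^{1/2}\big)\dif x .
\]
The last integral is at most $C\exp(C\mathscr O(h)^{1/4})$.
\end{proof}

\subsection{Counting high points}

The condition $|\{P_0\ge-y\}|\ge e^{-K/9}$ defines a compact subset of the torus of $(z_p)_{p\in\cP_0}$. Partition this torus into small boxes. If they are small enough, each box $\mathscr B$ that meets this subset has the following property: there is a compact set $E\subset(-H,H)$, with $|E|\ge e^{-K/8}$, on which $P_0\ge-y-1$ for every point of $\mathscr B$. It suffices to prove that
\begin{equation}\label{eq:box}
\limsup_{T\to\infty}\Pr_T\big(\mathscr B\cap\mathscr N^c\cap\{M_T\le m_T-y-CK^2\}\big)\le C\exp(-ce^{K/25})\,\Pr(\mathscr B).
\end{equation}

Let $J=\lfloor e^{K/25}\rfloor$. Cut $E$ into $2J$ consecutive pieces of equal measure, and keep every second one. This gives sets $E_1,\dots,E_J$ whose measures and mutual distances are at least $2e^{-K/4}$.

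With $C_0$ as in Lemma~\ref{lem:ballot}, define
\begin{equation}\label{eq:A}
\mathscr A=\{v\in\R^n:\ |v_j|\le a_j\text{ and }w_j(v)\le C_0-\beta_j\text{ for all }j,\ \ w_n(v)\ge-1\}.
\end{equation}
Its Gaussian measure $\mathsf p=\int_{\mathscr A}\prod\gamma(v_j)\dif v$ is at least $ce^{-n}$. With a large constant $C_1$, introduce the penalty
\[
\Pi(h,v)=\frac1K\sum_{j=1}^n\Big[(1+j^*)^2(P_j(h)-v_j)^2+\frac1{(1+j^*)^2}\Big]+\frac{\mathscr O(h)}{C_1K^8}.
\]
It is a sum $\sum_j\Pi_j$, where $\Pi_j>0$ involves only the block $j$. Put
\[
Z_i=\frac1{\mathsf p|E_i|}\int_{E_i}\int_{\mathscr A}\prod_{j=1}^nq_j(P_j(h)-v_j)\dif v\dif h .
\]
Let $Z_i'$ be the same expression with the extra factor $\Pi(h,v)$, and set
\[
\mathscr F_i=(1-Z_i/2)^2+Z_i'\ \ge0 .
\]

Suppose that $\Pi(h,v)<1$ for some $h\in E$ and $v\in\mathscr A$. Then $\sum_{j\ge1}P_j(h)\ge n\theta-C\sqrt K$ and $\mathscr O(h)\le C_1K^8$. On $\mathscr B\cap\mathscr N^c$, Lemma~\ref{lem:link} then gives $M_T>m_T-y-CK^2$. So on the event in \eqref{eq:box} we have $Z_i'\ge Z_i$, and hence $\mathscr F_i\ge1$, for every $i$.

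Majorize $\one_{\mathscr B}$ by a nonnegative polynomial $g$ with $\E g\le2\Pr(\mathscr B)$. Expand the product $\prod_i\mathscr F_i$. In each term, the factor belonging to the block $j$ contains at most $2J$ polynomials $q_j$ and at most $J$ polynomials $\Pi_j$. It is therefore $j$-admissible. By Lemmas~\ref{lem:mean}(a) and~\ref{lem:gauss}(a), the left side of \eqref{eq:box} is at most
\begin{equation}\label{eq:prodF}
2\,\Pr(\mathscr B)\,\limsup_{T\to\infty}\E\prod_{i\le J}\mathscr F_i .
\end{equation}

\begin{lemma}\label{lem:second}
If $C_1$ and then $K$ are large, we have $0.9\le\EG Z_i\le1.1$, $\EG Z_i'\le\frac14$ and $\EG Z_i^2\le2$. In particular $\EG\mathscr F_i\le0.85$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:q2}.

For the second, let $V$ be a real linear form in the variables of $\cP_j$. Regressing $V$ on $P_j(h)$ and using \eqref{eq:q1}, we get
\[
\EG[q_j(P_j(h)-v_j)V^8]\le Ca_j^8\,(\EG V^2)^4\,\gamma(v_j).
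\]
The two forms that occur in $\mathscr O(h)$ have standard deviation at most $C\min(1,(1+|x|)e^{j-n})$. So $\mathscr O$ contributes at most
\[
\frac{C}{C_1K^8}\sum_j(1+j^*)^{14}a_j^8e^{j-n}\le\frac C{C_1}
\]
to $\EG Z_i'$. By \eqref{eq:q1}, the rest of $\Pi$ contributes $O(1/K)$.

For the third claim, fix $h,h'\in E_i$. Write $q=q_j(P_j(h)-v_j)$ and $q'=q_j(P_j(h')-v_j')$, and let $\varrho_j$ be the correlation of $P_j(h)$ and $P_j(h')$. Since $\int\psi_j=1$, \eqref{eq:q1} and \eqref{eq:q2} give
\begin{equation}\label{eq:near}
\int_{|v_j'|\le a_j}\EG[qq']\dif v_j'\le(1+Ca_j\epsilon_j)\gamma(v_j).
\end{equation}
When $|\varrho_j|a_j^2\le1$, the formula for the bivariate Gaussian density also gives
\begin{equation}\label{eq:apart}
\EG[qq']\le(1+Ca_j\epsilon_j+C|\varrho_j|a_j^2)\gamma(v_j)\gamma(v_j').
\end{equation}
Let $\Gamma(h,h')=\mathsf p^{-2}\iint_{\mathscr A^2}\prod_j\EG[qq']\dif v\dif v'$. If $|h-h'|\ge e^{-K/2}$, then \eqref{eq:cov} and \eqref{eq:apart} show that $\Gamma\le3/2$.

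Otherwise define $k\in\{0,\dots,n\}$ by $e^{-K-k-1}<|h-h'|\le e^{-K-k}$, assigning all larger distances to $k=0$ and all smaller ones to $k=n$. Let $k'=\min(n,k+\lceil\log a_k\rceil)$. By \eqref{eq:cov}, $\sum_{j>k'}|\varrho_j|a_j^2\le1$. We use \eqref{eq:near} for $j\le k'$ and \eqref{eq:apart} for $j>k'$. By Lemma~\ref{lem:ballot}(b,c),
\[
\Gamma(h,h')\le C\,\mathsf p^{-1}e^{k'-n}(1+k'^*)^{-18}\le CK^2e^k(1+k^*)^{-2}.
\]
So the integral of $\Gamma(h,\cdot)$ over $|h-h'|<e^{-K/2}$ is at most $CK^2e^{-K/2}$. This is smaller than $|E_i|/2$, and the claim follows.
\end{proof}

It remains to factor the expectation in \eqref{eq:prodF}. Write $\mathscr F_i=1-Z_i+\frac14Z_i^2+Z_i'$, and expand the product into $4^J$ terms. Up to its sign, each term is the integral of a product $\prod_j\prod_iQ_{j,i}$ against a positive measure. Here $Q_{j,i}$ has one of the forms $1$, $q$, $qq'$ or $q\,\Pi_j$, and involves only points within $1/t$ of $E_i$.

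Each $Q_{j,i}$ is at least $e^{-3d}$, where $d=\lceil e^{a_j/10}\rceil$. Hence $\prod_i\EG Q_{j,i}\ge\exp(-e^{a_j/5})$. Lemma~\ref{lem:gauss}(b) thus gives
\[
\E\prod_iQ_{j,i}=\Big(1+O\big(\exp(-\tfrac12e^{a_j/4})\big)\Big)\prod_i\EG Q_{j,i}.
\]
We multiply over $j$, integrate, and sum the $4^J$ terms. By Lemma~\ref{lem:second},
\[
\E\prod_i\mathscr F_i\le\prod_i\EG\mathscr F_i+C^J\exp(-\tfrac13e^{K/4})\le2\,(0.85)^J .
\]
With \eqref{eq:prodF}, this proves \eqref{eq:box} and Proposition~\ref{prop:L}. \qed

\appendix
\section{Ballot estimates}

Let $(\mathsf W_j)$ be the random walk started at $0$ with step density $\gamma$. We use the classical bounds
\begin{equation}\label{eq:ballot}
\begin{gathered}
\Pr\big(\max_{i\le j}\mathsf W_i\le a,\ a-\mathsf W_j\in[b,b+1]\big)\le\frac{C(1+a)(1+b)}{(1+j)^{3/2}}\qquad(a,b\ge0),\\
\Pr\big(\max_{i\le n}\mathsf W_i\le0,\ \mathsf W_n\ge-1\big)\ge cn^{-3/2};
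\end{gathered}
\end{equation}
see \cite[Appendix A]{Shi}. In the next lemma, sets of vectors are measured with the density $\prod_i\gamma(v_i)$.

\begin{lemma}\label{lem:ballot}
There is an absolute constant $C_0$ such that the following hold for large $K$ and $n$.
\begin{enumerate}
\item[(a)] For $1\le j\le n$ and $x\in\R$, the set $\{w_i\le K+\beta_i+2\text{ for }i<j,\ w_j\in[x,x+1]\}$ has measure at most $Ce^{-j}(K+\beta_j)^3(1+|x|)e^{-2\theta x}$.
\item[(b)] The set $\mathscr A$ in \eqref{eq:A} has measure at least $ce^{-n}$.
\item[(c)] The projection of $\mathscr A$ onto the coordinates $j>k$ has measure at most $Ce^{k-n}(1+k^*)^{-18}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\prod_{i\le j}\gamma(v_i)=e^{-j\theta^2-2\theta w_j}\prod_{i\le j}\gamma(v_i-\theta)$. Under the last product, $(w_j)$ has the law of $(\mathsf W_j)$. Moreover $e^{-j\theta^2}\asymp e^{-j}n^{3j/(2n)}$, and $n^{j/n}\le C(1+j)$ for $0\le j\le n$.

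(a) Decompose according to the time $i$ and the height of the maximum of $\mathsf W$ up to time $j$. Apply \eqref{eq:ballot} to the reversed walk before time $i$ and to the walk after it. The probability for $\mathsf W$ is at most
\[
C(1+|x|)\sum_{i\le j}\frac{(K+\beta_i)^3}{(1+i)^{3/2}(1+j-i)^{3/2}}\le\frac{C(1+|x|)(K+\beta_j)^3}{(1+j)^{3/2}}.
\]
Here we used $\beta_i\le\beta_j+10\log(1+\min(i,j-i))$.

(b) Start from the second event in \eqref{eq:ballot}. The part of it on which $\mathsf W_j>C_0-\beta_j$ is empty unless $\beta_j>C_0$. In that case it has probability at most $C\beta_j^3(1+j^*)^{-3/2}n^{-3/2}$. The part on which the $j$th step has modulus in $[b,b+1]$ has probability at most $C(1+b)^2e^{-b^2}n^{-3/2}$, as we see by deleting that step. We sum over $j$, and over $b\ge a_j-2$. If $C_0$ and $K$ are large, the total is less than half of $cn^{-3/2}$.

(c) On $\mathscr A$ we have $w_n-w_j\ge\beta_j-C_0-1$ for all $j\ge k$. Apply \eqref{eq:ballot} to the reversed walk of length $n-k$. The measure is at most
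\[
Ce^{k-n}\sum_{x\ge\beta_k-C_0-2}(1+|x|)e^{-2\theta x}\le Ce^{k-n}(1+k^*)^{-18}.\qedhere
\]
\end{proof}

\end{document}
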